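\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The rate of divergence of Fourier series]{On the rate of divergence of Fourier series in one and several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{42A20, 42B05, 42B08}

\keywords{Fourier series on $L^1$, growth of partial sums, everywhere divergence, cubic partial sums, Orlicz classes, digital nets}

\begin{abstract}
We disprove Konyagin's conjecture that the Fourier partial sums of an integrable function on $\T$ are $o(\sqrt{\log n})$ almost everywhere, and we construct a function in $L\sqrt{\log L}$ whose Fourier series diverges everywhere. On $\T^d$, $d\ge2$, we show that cubic partial sums can diverge everywhere in $L(\log L)^\alpha$ for each $\alpha<d-\frac12$. Earlier examples reached the exponent $d-1$.
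\end{abstract}

\maketitle

\section{Introduction}

Write $\T=\mathbb{R}/\Z$ and $e(\theta)=e^{2\pi i\theta}$. For $f\in L^1(\T^d)$ and $n\ge0$, put
\[
S_nf(x)=\sum_{|k|_\infty\le n}\widehat f(k)\,e(k\cdot x).
\]
These are the usual partial sums when $d=1$, and the cubic partial sums when $d\ge2$. On the circle, they converge almost everywhere for $f\in L^p$, $p>1$, by the theorems of Carleson~\cite{carl66} and Hunt~\cite{hun68}. For $f\in L^1$ they may diverge everywhere, as Kolmogorov~\cite{kolm26} showed. Three classical questions concern what happens in between:
\begin{itemize}
\item What is the almost everywhere order of growth of $S_nf$ for $f\in L^1(\T)$?
\item Which classes $\varphi(L)=\{f\in L^1:\int\varphi(|f|)<\infty\}$ contain a function whose Fourier series diverges almost everywhere?
\item How do the answers depend on the dimension?
\end{itemize}
Throughout, $\varphi$ is a nonnegative nondecreasing function on $[0,\infty)$, and $\psi$ is a positive sequence.

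The first question heads the list in Wilson's paper~\cite{wil13} on strong means. Strong summability confines large values of $S_nf(x)$ to a set of indices of density zero, but it does not determine their size. Hardy~\cite{hard13} proved that $S_nf(x)=o(\log n)$ almost everywhere. In the other direction, Konyagin~\cite{kon00} showed that any rate $o(\sqrt{\log n/\log\log n})$ can be exceeded. Gabdullin~\cite{gab26} recently removed the double logarithm, and his theorem contains the following statement.

\begin{theorem}[Gabdullin]\label{gab}
If $\psi(n)=o(\sqrt{\log n})$, then some $f\in L^1(\T)$ satisfies $\limsup|S_nf|/\psi(n)=\infty$ everywhere. If $\varphi(u)=o(u\sqrt{\log u})$, then some $f\in\varphi(L)$ has an everywhere divergent Fourier series.
\end{theorem}

This reaches the threshold predicted by Konyagin in his ICM address \cite[Conjecture 2.3]{kon06}. He conjectured that $S_nf(x)=o(\sqrt{\log n})$ almost everywhere for every $f\in L^1(\T)$. Our first result shows that the conjecture is false.

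\begin{theorem}\label{growth}
If $\psi(n)=o\big(\sqrt{\log n\,\log\log\log n}\,\big)$, then there is $f\in L^1(\T)$ such that
\[
\limsup_{n\to\infty}\frac{|S_nf(x)|}{\psi(n)}=\infty\qquad\text{for almost every }x\in\T.
\]
\end{theorem}

Regarding the second question, Antonov~\cite{ant96} proved almost everywhere convergence in $L\log L\log\log\log L$, and the preprint~\cite{oai26} announces it in $L\log L$. Theorem~\ref{gab} leaves $L\sqrt{\log L}$ as the natural candidate for the endpoint. We show that convergence fails there as well.

\begin{theorem}\label{orlicz}
If $\varphi(u)=o\big(u\sqrt{\log u\,\log\log\log u}\,\big)$, then there is $f\in\varphi(L)(\T)$ such that $\sup_n|S_nf(x)|=\infty$ for every $x\in\T$.
\end{theorem}

The largest gain concerns the third question. For $d\ge2$, Antonov~\cite{ant04} proved that cubic sums converge almost everywhere in $L(\log L)^d\log\log\log L$. The best negative result known to us is due to Konyagin~\cite{kon95} and dates from 1995. It gives divergence in $\varphi(L)$ when
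\[
\varphi(u)=o\big(u(\log u)^{d-1}\log\log u\big).
\]
We raise the exponent from $d-1$ to $d-\frac12$. For large $u$, set
\[
\Lambda_1(u)=\sqrt{\log u\,\log\log\log u},\qquad
\Lambda_2(u)=(\log u)^{3/2},\qquad
\Lambda_d(u)=\frac{(\log u)^{d-1/2}}{\sqrt{\log\log u}}\quad(d\ge3).
\]
Extend these by constants to positive nondecreasing functions on $[0,\infty)$.

\begin{theorem}\label{high d}
Let $d\ge2$.
\begin{enumerate}
\item[(a)] If $\psi(n)=o(\Lambda_d(n))$, then there is $f\in L^1(\T^d)$ such that $\limsup|S_nf|/\psi(n)=\infty$ almost everywhere.
\item[(b)] If $\varphi(u)=o(u\Lambda_d(u))$, then there is $f\in\varphi(L)(\T^d)$ such that $\sup_n|S_nf|=\infty$ everywhere.
\end{enumerate}
\end{theorem}

Our functions are complex-valued. Real examples for the almost everywhere statements are given by $\re(e(\theta)f)$ for almost every $\theta$. We do not determine the exact thresholds: their exponents lie between $d-\frac12$ and $d$. However, the transference theorem of~\cite{ant04} turns convergence in $L(\log L)^\alpha(\T)$ into convergence in $L(\log L)^{\alpha+d-1}(\T^d)$. So the exponent $d-\frac12$ cannot be raised without also raising the exponent $\frac12$ on the circle.

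\medskip
As in \cite{kon00,gab26}, we perturb the atoms of a discrete measure so that a character can imitate the sign of the Hilbert kernel. Gabdullin does this on $L$ dyadic scales with frequencies below $e^{CL^2}$. Three further ingredients give the theorems.

First, on a set of measure about $2^{-t}$ the imitation can be sustained for $tL$ scales with frequencies below $e^{CtL^2}$, instead of $e^{Ct^2L^2}$. A single measure can carry $2^t$ independent attempts of different sizes. This gives Theorem~\ref{growth}.

Second, polynomials of very different heights can be combined so that their maximal functions add up at one cut of the spectrum. Independent variables with tails of order $1/\lambda$ gain a logarithm when they are summed, and this gives Theorem~\ref{orlicz}. The same feature of weak $L^1$ underlies Lie's counterexample for lacunary partial sums~\cite{lie17}.

Third, on $\T^d$ we use the imitation in about $(\log n/L)^{d-1}$ boxes of equal volume and different shapes around each atom. Counting such boxes is an idea going back to Bohr and Saks, and our point sets are random digital nets in the sense of~\cite{nie92}. The difficulty is that the shapes must share one perturbation, and so they interfere with each other. We arrange for the interference to be a sum of an odd number of translations of a vector space over $\F_2$. Such an operator is its own inverse, so the choice of frequency can undo it exactly.

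Section~2 constructs the sign patterns and converts them into trigonometric polynomials. Section~3 contains the three constructions just described. Section~4 deduces the theorems by standard arguments. We use only textbook facts about Fourier series, for which see~\cite{zygmund59}. Implicit constants, and the constants $c$ and $C$, depend at most on $d$.

\section{Sign patterns and trigonometric polynomials}

Let $q=2^K$. We identify an integer $0\le u<q$ with its binary digits $u_1,\dots,u_K$, the most significant one first. Call a sequence $c(0),\dots,c(q-1)$ of unimodular numbers \emph{coherent at $v$} if
\[
\frac q4\le v<\frac{3q}4\qquad\text{and}\qquad\Big|\sum_{u\ne v}\frac{c(u)}{v-u}\Big|\ge\frac K2.
\]
Let $J_i(v)$ be the set of the $2^{K-i}$ integers whose digits first differ from those of $v$ in position $i$. Let $V_L$ be the set of $v$ such that $v_j=0$ whenever $L$ divides $j$.

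\begin{lemma}\label{coherence}
There is an absolute $\varepsilon_0>0$ with the following property. Let $K\ge L\ge4$. For $v\in V_L$ let $c_v$ be unimodular sequences, possibly random, such that
\begin{equation}\label{close}
\mathbb{E}\ 2^{i-K}\sum_{u\in J_i(v)}|c_v(u)-\sgn(v-u)|\le\varepsilon_0\qquad(v\in V_L,\ 1\le i\le K).
\end{equation}
Then, for some realization, $c_v$ is coherent at $v$ for at least a quarter of all $v\in V_L$.
\end{lemma}

\begin{proof}
Choose $v$ uniformly in $V_L$, independently of the sequences. Let $s_i\le K-i$ be the length of the run of equal digits of $v$ that starts in position $i+1$. The distance from $v$ to $J_i(v)$ is at least $2^{K-i-s_i-1}$. Hence
\[
\sum_{u\in J_i(v)}|v-u|^{-2}\lesssim2^{s_i+i-K}.
\]
At most $s/4+1$ out of $s$ consecutive digits of $v$ are prescribed, so $\mathbb{P}(s_i\ge s)\le4\cdot2^{-3s/4}$. By Cauchy--Schwarz on each $J_i(v)$ and by \eqref{close},
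\[
\mathbb{E}\sum_{u\ne v}\frac{|c_v(u)-\sgn(v-u)|}{|v-u|}
\lesssim\sqrt{\varepsilon_0}\,\sum_{i=1}^K\mathbb{E}\,2^{s_i/2}\lesssim\sqrt{\varepsilon_0}\,K.
\]
For small $\varepsilon_0$, the sum on the left is at most $K/10$ with probability at least $3/4$. On the other hand, $\sum_{u\ne v}|v-u|^{-1}\ge K\log2$. Finally, $q/4\le v<3q/4$ with probability $1/2$.
\end{proof}

The case $t=1$ of the next lemma is a variant of \cite[Proposition 2.2]{gab26}, from which we take the encoding by sparse digits. The new point is that $D$ is linear in $t$.

\begin{lemma}\label{cyclic}
There is an absolute integer $C_0$ with the following property. Let $L\ge4$ and $1\le t\le L$, and put $K=tL$ and $D=C_0tL^2$. Then there are a set $V\subset[0,2^K)$ with $\#V\ge2^{K-t-2}$, integers $1\le\alpha(v)<2^D$, and numbers $\beta(u)\in2^{-D}\Z\cap[0,1)$, such that
\[
u\mapsto e(\alpha(v)\beta(u))\quad\text{is coherent at $v$ for every }v\in V.
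\]
\end{lemma}

\begin{proof}
Let $m=C_1L$, where $C_1$ is a large integer, and put $C_0=3C_1$. To each binary word $w$ of length less than $K$, attach an independent uniform random integer $0\le h(w)<m$. Put
\[
p_j(u)=2jm+h(u_1\dots u_{j-1}).
\]
Let $\ell(u)$ be the least multiple $j$ of $L$ with $u_j=1$, and let $\ell(u)=K$ if there is none. For $v\in V_L$ and $0\le u<2^K$, define
\[
\alpha(v)=\sum_{j:\ v_j=0}2^{p_j(v)},\qquad
\beta(u)=\sum_{k\le\ell(u):\ u_k=1}2^{-p_k(u)-1}.
\]
These numbers lie in the required ranges.

Let $u\in J_i(v)$. Since $v\in V_L$, we have $\ell(u)\ge i$. The product $\alpha(v)\beta(u)$ is a sum of terms $2^{p_j(v)-p_k(u)-1}$, which we classify as follows.
\begin{itemize}
\item The terms with $j>k$ are integers, and those with $j<k$ are at most $2^{-m}$.
\item There are no terms with $j=k<i$, because $u_j=v_j$ in this range.
\item The term with $j=k=i$ is present exactly when $u>v$, and then it equals $1/2$.
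\item A term with $j=k>i$ can be present only if $j\le\ell(u)$. It involves the labels of two distinct words, so its expected fractional part is at most $m^{-1}\sum_{s\ge0}2^{-s-1}=1/m$.
\end{itemize}
Consequently
\[
\mathbb{E}\,|e(\alpha(v)\beta(u))-\sgn(v-u)|\le2\pi\Big(\frac{\ell(u)-i}{m}+K^22^{-m}\Big).
\]
On $J_i(v)$ the digits after the $i$-th are free, so the mean of $\ell(u)-i$ is at most $2L$. Also $K\le L^2$. Thus \eqref{close} holds when $C_1$ is large. Since $\#V_L=2^{K-t}$, Lemma~\ref{coherence} completes the proof.
\end{proof}

In higher dimensions we need a version with more symmetry. The function $g_v$ below is a modulo $2$ form of the sliding window statistic of \cite[Section 4]{gab26}. Translation in $\F_2^L$ means digitwise addition.

\begin{lemma}\label{binary}
Let $L\ge4$. There is a translation-invariant vector space $\mathcal G$ of functions $\F_2^L\to\F_2$ with $\dim\mathcal G\lesssim L^2$, and a set $V\subset\F_2^L$ with $\#V\ge2^{L-3}$, with the following property. For each $v\in V$ there is $g_v\in\mathcal G$ such that $(-1)^{g_v}$ is coherent at $v$.
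\end{lemma}

\begin{proof}
Let $r$ be the least integer with $2L2^{-r}\le\varepsilon_0$. Let $\mathcal G$ be spanned by the functions that depend on at most $r+1$ consecutive digits. This space is translation invariant and has dimension at most $L2^{r+1}\lesssim L^2$. Put
\[
g_v(u)=\sum_{j:\ v_j=0}u_j\prod_{\max(1,j-r)\le k<j}(1+u_k+v_k).
\]
Let $u\in J_i(v)$. The terms with $j<i$ or $i<j\le i+r$ vanish, and the index $j=i$ contributes $1$ exactly when $u>v$. Each remaining term is nonzero on at most a fraction $2^{-r}$ of $J_i(v)$. So \eqref{close} holds with $K=L$.
\end{proof}

We now pass to trigonometric polynomials. The degree of a polynomial on $\T^d$ is the largest value of $|k|_\infty$ on its spectrum. Write $\sigma(x)=x_1+\dots+x_d$ and
\[
U_mP(x)=\sum_{k_1,\dots,k_d\le m}\widehat P(k)e(k\cdot x),\qquad U^*P=\max_{m\in\Z}|U_mP|.
\]
Let $W_Z$ be the de la Vall\'ee Poussin kernel on $\T$ whose coefficients equal $1$ on $[-Z,Z]$. It has degree less than $2Z$ and satisfies $\|W_Z\|_1\le3$.

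\begin{proposition}\label{realize}
Let $N\ge2$ be a power of two, and let $\mu$ be a probability measure on the grid $\Gamma_N=\{0,\frac1N,\dots,\frac{N-1}N\}^d$. Let $\beta:\Gamma_N\to\T$, and let $\Xi\ge1$ be an integer. There is a polynomial $P$ on $\T^d$, with $\|P\|_1\le3$ and degree at most $N^C\Xi$, that has the following property.

Let $q=2^K$, with $K$ sufficiently large in terms of $d$. Let a dyadic box $R\subset[0,1)^d$ be divided into boxes $R_u$, $u\in\{0,\dots,q-1\}^d$, by cutting each side into $q$ equal parts of length at least $1/N$. Suppose that $x\in R_v$ and that:
\begin{enumerate}
\item[(a)] for some $\lambda\ge1$, we have $\mu(R_u)=\lambda|R_u|$ for all $u$;
\item[(b)] for some integer $1\le\xi\le\Xi$, some $|\omega|=1$, and some sequences $c_l$ coherent at $v^l$,
\[
\Big|e(\xi\beta(y))-\omega\prod_{l=1}^dc_l(u^l)\Big|\le\frac1K\qquad\text{for all $u$ and all }y\in R_u\cap\operatorname{supp}\mu.
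\]
\end{enumerate}
Here $u^l$ and $v^l$ are the coordinates of $u$ and $v$. Then there are integers $N\le a<b\le N^C\xi$ such that
\[
|S_bP(x)-S_aP(x)|=|U_bP(x)-U_aP(x)|\gtrsim\lambda K^d.
\]
\end{proposition}

\begin{proof}
Take $\beta(y)\in[0,1)$. Put $Q=N^{d+2}$, $Z=(\Xi+1)Q^{d+1}$, and
\[
\theta(y)=\sum_{l=1}^dy_lQ^{-l}+\beta(y)Q^{-d-1}.
\]
Let $F$ be the product Fej\'er kernel, with $\widehat F(k)=\prod_l(1-|k_l|/N)_+$. Define
\[
P(x)=e(N\sigma(x))\int F(x-y)\,W_Z\big(4N\sigma(x)+\theta(y)\big)\,d\mu(y).
\]
For fixed $y$, the modulus of the last factor has spectrum in $4N\Z^d$. It is therefore orthogonal to $F(\cdot-y)-1$, and so $\|P\|_1\le\|W_Z\|_1\le3$. The degree bound is clear.

The spectrum of $P$ lies in the cubes $(4jN,(4j+2)N)^d$, $j\in\Z$. Let $1\le\zeta\le Z$, $a=4\zeta N$ and $b=a+N$. Both $S_b-S_a$ and $U_b-U_a$ select the lower orthant of the cube with $j=\zeta$, and nothing else. Thus both differences have modulus
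\begin{equation}\label{orthant}
\Big|\int e(\zeta\theta(y))\prod_l\Delta(x_l-y_l)\,d\mu(y)\Big|,\qquad
\Delta(s)=\sum_{k=0}^{N-1}\Big(1-\frac kN\Big)e(-ks).
\end{equation}
We have $|\Delta|\le N$. With $z=e(-s)$ and $0<|s|\le1/2$, we also have
\begin{equation}\label{kernel}
\Delta(s)=\frac1{1-z}-\frac{z(1-z^N)}{N(1-z)^2}=\frac1{2\pi is}+O\Big(1+\frac1{Ns^2}\Big).
\end{equation}

Take $\zeta=\sum_lm_lQ^l+\xi Q^{d+1}$, with $0\le m_l<N$ still to be chosen. Since $Qy_l$ is an integer,
\[
\zeta\theta(y)\equiv m\cdot y+\xi\beta(y)+O(N/Q)\pmod1.
\]
The error changes \eqref{orthant} by $O(1)$. Every character of $\T^d$ agrees on $\Gamma_N$ with one of the functions $e(m\cdot y)$. It therefore suffices to find a function $\eta$ with $\|\widehat\eta\|_{\ell^1}\lesssim1$ such that
\begin{equation}\label{localized}
\Big|\int\eta(y)\,e(\xi\beta(y))\prod_l\Delta(x_l-y_l)\,d\mu(y)\Big|\gtrsim\lambda K^d.
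\end{equation}

Let $\tau(s)=(2-|s|)_+-(1-|s|)_+$, and let $\delta_1,\dots,\delta_d$ be the side lengths of the boxes $R_u$. Take $\eta(y)=\prod_l\eta_l(y_l)$, where $\eta_l$ is the periodization of
\[
\tau\Big(\frac{8(y_l-x_l)}{q\delta_l}\Big)-\tau\Big(\frac{y_l-x_l}{2\delta_l}\Big).
\]
Triangle functions have nonnegative Fourier transforms, so $\|\widehat\eta\|_{\ell^1}\le6^d$. Since $q/4\le v^l<3q/4$, the function $\eta$ vanishes outside $R$.

Put $\kappa(j)=1/j$ for $j\ne0$, and $\kappa(0)=0$. We claim that for $y\in R_u$,
\begin{equation}\label{discrete}
\big|2\pi i\,\delta_l\,\eta_l(y_l)\Delta(x_l-y_l)-\kappa(v^l-u^l)\big|\le\varepsilon(|v^l-u^l|),
\qquad\text{where }\sum_{j=0}^{q-1}\varepsilon(j)\lesssim1.
\end{equation}
Write $j=|v^l-u^l|$. If $j\le1$, then $\eta_l(y_l)=0$. If $5\le j\le q/8-1$, then $\eta_l(y_l)=1$; since $1/N\le\delta_l\le1/q$, formula \eqref{kernel} allows $\varepsilon(j)\lesssim j^{-2}+q^{-1}$. For the remaining $j$ it allows $\varepsilon(j)\lesssim1/j$. This proves the claim.

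Finally, $\mu(R_u)=\lambda\prod_l\delta_l$ and $\sum_{|j|<q}|\kappa(j)|\lesssim K$. By (b) and \eqref{discrete}, the integral in \eqref{localized} equals
\[
\frac{\lambda\omega}{(2\pi i)^d}\prod_{l=1}^d\ \sum_{j\ne v^l}\frac{c_l(j)}{v^l-j}+O(\lambda K^{d-1}).
\]
Coherence now gives \eqref{localized}.
\end{proof}

\section{Fourier Series}

We start with the polynomials needed for Theorem~\ref{growth}. The index at which they are large varies over many orders of magnitude from point to point.

\begin{proposition}\label{poly growth}
There is $c>0$ such that, for every $j$, some polynomial $P$ on $\T$ satisfies
\begin{equation}\label{G}
\|P\|_1\le3,\qquad\Big|\Big\{x:\ \max_{n\ge j}\frac{|S_nP(x)|}{\Lambda_1(n)}\ge c\Big\}\Big|\ge c.
\end{equation}
\end{proposition}

\begin{proof}
Let $t$ be large and put $J=2^t$. For $1\le\nu\le J$, apply Lemma~\ref{cyclic} with this $t$ and with $L_\nu=2^{J+\nu}$. Denote the resulting objects by $K_\nu,D_\nu,V_\nu,\alpha_\nu,\beta_\nu$. Note that $D_{\nu+1}=4D_\nu$. Let $N=2^{K_1+\dots+K_J}$, so that
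\begin{equation}\label{depth}
\log_2N\le2t\,4^J\le D_1.
\end{equation}
Split the first $\log_2N$ binary digits of a point $x\in[0,1)$ into consecutive words $x^{1},\dots,x^{J}$ of lengths $K_1,\dots,K_J$. Let $P$ be the polynomial of Proposition~\ref{realize} for the uniform measure on $\Gamma_N$, for $\Xi=4^{D_J}$, and for
\[
\beta(y)=\sum_{\nu=1}^J2^{-D_\nu}\beta_\nu(y^{\nu}).
\]

The events $x^\nu\in V_\nu$ are independent, and each has measure at least $1/(4J)$. Their union therefore has measure at least $1-e^{-1/4}$. Fix $x$ and $\nu$ with $x^\nu\in V_\nu$, and put $\xi=2^{D_\nu}\alpha_\nu(x^\nu)$. In $\xi\beta(y)$, the terms of index less than $\nu$ are integers. Those of index greater than $\nu$ add up to $O(4^{-D_\nu})$. Hence
\[
e(\xi\beta(y))=e\big(\alpha_\nu(x^\nu)\beta_\nu(y^\nu)\big)+O(4^{-D_\nu}).
\]
Apply Proposition~\ref{realize} to the dyadic interval determined by $x^1,\dots,x^{\nu-1}$, with $\lambda=1$ and $K=K_\nu$. In view of \eqref{depth}, there is an index $n$ with
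\[
N\le n\le2^{CD_\nu},\qquad|S_nP(x)|\gtrsim K_\nu=tL_\nu.
\]
Since $\log D_\nu\lesssim J$, we have $\log\log D_\nu\lesssim t$. Thus $\Lambda_1(n)\lesssim\sqrt{tD_\nu}\lesssim tL_\nu$. Finally, $N\ge j$ when $t$ is large.
\end{proof}

\subsection{Orlicz classes}
For Theorem~\ref{orlicz}, we first concentrate the measure in order to give the maximal function a heavy tail.

\begin{lemma}\label{tail}
Let $t\ge1$, and let $L$ be larger than an absolute constant. There are a polynomial $P$ on $\T$ and a function $r$, depending only on the first $t(L+1)$ binary digits, such that
\[
\|P\|_1\le3,\quad\deg P<2^{CtL^2},\quad U^*P\gtrsim Lr,\quad0\le r\le2^t,\quad\int_\T r\ge\frac t{16}.
\]
\end{lemma}

\begin{proof}
Take $D,V,\alpha,\beta_0$ from Lemma~\ref{cyclic} with $K=L$, so that $D=C_0L^2$ and $\#V\ge2^{L-3}$. Put $N=2^{t(L+1)}$. Write the first $\log_2N$ digits of $x$ as
\[
x^0,\ \epsilon_0(x),\ x^1,\ \epsilon_1(x),\ \dots,\ x^{t-1},\ \epsilon_{t-1}(x),
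\]
where each $x^s$ is a word of length $L$ and each $\epsilon_s$ is a single digit. Let $\mu$ be uniform on the points of $\Gamma_N$ at which all $\epsilon_s$ vanish. Let $P$ be given by Proposition~\ref{realize}, with $\Xi=4^{tD}$ and
\[
\beta(y)=\sum_{s=0}^{t-1}4^{-sD}\beta_0(y^s).
\]
Set $r(x)=2^s$ if $s$ is the first index with $\epsilon_s(x)=1$ and, in addition, $x^s\in V$. Set $r(x)=0$ otherwise. Each value of $s$ contributes at least $1/16$ to $\int r$.

Suppose that $r(x)=2^s$, and let $\xi=4^{sD}\alpha(x^s)$. Then
\[
e(\xi\beta(y))=e(\alpha(x^s)\beta_0(y^s))+O(2^{-D}).
\]
Proposition~\ref{realize} applies to the interval determined by the first $s(L+1)$ digits of $x$, with $\lambda=2^s$ and $K=L$. It gives $U^*P(x)\gtrsim2^sL$.
\end{proof}

\begin{proposition}\label{poly orlicz}
There is $c>0$ such that, for every $\delta>0$, some polynomial $P$ on $\T$ satisfies
\begin{equation}\label{O}
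\|P\|_1\le\delta,\qquad\int|P|\,\Lambda_1(|P|)\le\frac1c,\qquad|\{U^*P\ge c\}|\ge c.
\end{equation}
\end{proposition}

\begin{proof}
As before, let $t$ be large, $J=2^t$ and $L_\nu=2^{J+\nu}$ for $1\le\nu\le J$. Let $P_\nu$ and $r_\nu$ come from Lemma~\ref{tail} with the parameters $t$ and $L_\nu$. Put $N_\nu=2^{CtL_\nu^2}$, where the integer $C$ is so large that $\deg P_\nu<N_\nu$ and $r_\nu$ depends only on the first $\log_2N_\nu$ digits. Set
\[
M_\nu=2N_\nu,\qquad H_0=1,\qquad H_\nu=2^8N_\nu H_{\nu-1}.
\]
Starting from $Q_0=0$, define
\begin{equation}\label{recursion}
Q_\nu(x)=\frac1{L_\nu}P_\nu(x)\,W_{32H_{\nu-1}}(M_\nu x)+Q_{\nu-1}(16M_\nu x).
\end{equation}
By induction $\deg Q_\nu<H_\nu$. Since the $L_\nu$ grow geometrically, $\log H_\nu\lesssim tL_\nu^2$.

The first term in \eqref{recursion} places copies of the spectrum of $P_\nu$ in every gap of the spectrum of the second term. One cut can therefore serve both. To make this precise, write $U^+Q=\max_m\re U_mQ$, let $\|\cdot\|$ denote the distance to $\Z$, and put
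\[
X_\nu(x)=r_\nu(x)\,\mathbf 1_{[\frac5{16},\frac38)+\Z}(M_\nu x),\qquad
Y_\nu(x)=\frac{|P_\nu(x)|}{L_\nu\|M_\nu x\|}.
\]

\medskip
\noindent\textbf{Claim:} For almost every $x$,
\begin{equation}\label{addition}
U^+Q_\nu(x)\ge U^+Q_{\nu-1}(16M_\nu x)+cX_\nu(x)-CY_\nu(x).
\end{equation}

Let $|b|\le H_{\nu-1}$, $-N_\nu\le a<N_\nu$, and $k=16b+j$ with $j\in\{1,2,3\}$. Inspection of the spectra gives
\begin{align*}
U_{a+kM_\nu}Q_\nu(x)&=U_bQ_{\nu-1}(16M_\nu x)+\frac1{L_\nu}e(kM_\nu x)\,U_aP_\nu(x)\\
&\qquad+\frac1{L_\nu}P_\nu(x)\,(U_{k-1}W_{32H_{\nu-1}})(M_\nu x).
\end{align*}
Summation by parts shows that the last term is $O(Y_\nu(x))$. Choose $b$ to maximize the real part of the first term. If $X_\nu(x)=0$, take $a=-N_\nu$, so that the second term vanishes. Otherwise choose $a$ with $|U_aP_\nu(x)|=U^*P_\nu(x)$. In this case the three points $e(jM_\nu x)$ divide the circle into arcs of at most $3/8$ of a turn. For one choice of $j$, the real part of the second term is then at least a third of its modulus. This proves the claim.

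\medskip
Put $x_J=x$ and $x_{\nu-1}=16M_\nu x_\nu$. Iterating \eqref{addition} gives
\[
U^*Q_J(x)\ge c\sum_\nu X_\nu(x_\nu)-C\sum_\nu Y_\nu(x_\nu).
\]
The variables $X_\nu(x_\nu)$ depend on disjoint blocks of digits of $x$, so they are independent. They take values in $[0,J]$ and have means at least $t/256$. Their sum thus has mean $m\ge Jt/256$ and variance at most $Jm$. By Chebyshev's inequality, it is at least $m/2$ outside a set of measure $O(1/t)$.

Outside a set of measure $5/J$, we have $|P_\nu(x_\nu)|\le J^2$ and $\|M_\nu x_\nu\|\ge J^{-2}$ for all $\nu$. There $\sum_\nu Y_\nu(x_\nu)\le J^42^{-J}$. Hence, for large $t$,
\begin{equation}\label{large}
|\{U^*Q_J\ge cJt\}|\ge\tfrac12.
\end{equation}

It remains to estimate the size of $Q_J$. Unwinding \eqref{recursion} gives $Q_J(x)=\sum_\nu G_\nu(x_\nu)$, where $G_\nu$ is the first term in \eqref{recursion}. By Bernstein's inequality, for every $x$,
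\[
\frac1{M_\nu}\sum_{k=1}^{M_\nu}\Big|P_\nu\Big(x+\frac k{M_\nu}\Big)\Big|\le\|P_\nu\|_1+\frac{\|P_\nu'\|_1}{M_\nu}\lesssim1.
\]
It follows that $\|G_\nu\|_1\lesssim1/L_\nu$, and then that $\|G_\nu\|_\infty\lesssim H_\nu$. For nonnegative numbers $a_1,\dots,a_J$ with sum $s$, we have
\[
s\,\Lambda_1(s)\le2\sum_\nu a_\nu\Lambda_1(J^2a_\nu).
\]
Indeed, the terms with $a_\nu\ge J^{-1}\max_ka_k$ contribute at least half of $s$, and each of them satisfies $s\le J^2a_\nu$. Moreover,
\[
\Lambda_1(CJ^2H_\nu)\lesssim\sqrt{tL_\nu^2\cdot t}=tL_\nu.
\]
Therefore
\[
\int|Q_J|\,\Lambda_1(|Q_J|)\lesssim Jt,\qquad\|Q_J\|_1\lesssim2^{-J}.
\]
Together with \eqref{large}, this shows that $P=Q_J/(Jt)$ satisfies \eqref{O} for large $t$.
\end{proof}

\subsection{Higher-dimensional results}
In a box on which the measure has density $\lambda$, Proposition~\ref{realize} produces a partial sum of size $\lambda L^d$. Using $O(TL)$ digits in each coordinate, we shall obtain about $T^{d-1}$ shapes of such boxes. This lets us take $\lambda\approx T^{d-1}$ and still cover a fixed proportion of the torus.

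\begin{proposition}\label{poly high d}
For $d\ge2$, the conclusions of Propositions~\ref{poly growth} and~\ref{poly orlicz} hold on $\T^d$, with $\Lambda_d$ in place of $\Lambda_1$.
\end{proposition}

\begin{proof}
Let $L$ be large. Put $T=L\lceil\log L\rceil$ if $d\ge3$, and $T=L$ if $d=2$. We shall find a polynomial $P$ with $\|P\|_1\le3$ and degree at most $e^{CTL}$, and a set $E$ with $|E|\gtrsim1$, such that every $x\in E$ satisfies
\begin{equation}\label{goal}
|S_bP(x)-S_aP(x)|=|U_bP(x)-U_aP(x)|\gtrsim T^{d-1}L^d
\end{equation}
for some $2^L\le a<b\le e^{CTL}$. Our choice of $T$ gives
\[
T^{d-1}L^d=(TL)^{d-1}L\approx\Lambda_d(e^{CTL}).
\]
So \eqref{G} follows at once. Since $\|P\|_\infty\le e^{CTL}$, the polynomial $P/(T^{d-1}L^d)$ satisfies \eqref{O} for large $L$. We treat $d\ge3$ first.

\medskip
\noindent\emph{Step 1: the shapes.}
For $1\le l\le d$ and $1\le j\le T$, choose linear forms $f_{l,j}$ on $\F_2^T$ and $f'_{l,j}$ on $\F_2^{T-2}$, uniformly and independently. A \emph{shape} is a vector $k=(k_1,\dots,k_d)$ of positive integers with sum $T-1$. Put $I_k=\{(l,j):j\le k_l\}$. Call $k$ \emph{good} if the following conditions hold.
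\begin{enumerate}
\item[(i)] The forms $f_{l,j}$, $(l,j)\in I_k$, are linearly independent. Denote their common kernel by $\{0,a_k\}$.
\item[(ii)] For every $l$, we have $f_{l,k_l+1}(a_k)=1$ and $\sum_{j=1}^Tf_{l,j}(a_k)=1$ in $\F_2$.
\item[(iii)] The forms $f'_{l,j}$, $(l,j)\in I_k$, span the dual of $\F_2^{T-2}$. They then satisfy exactly one nontrivial relation, say $\sum_{(l,j)\in\Sigma_k}f'_{l,j}=0$.
\item[(iv)] The set $\Sigma_k$ contains $(l,k_l)$ for every $l$.
\end{enumerate}
Each of (i) and (iii) has probability at least $\prod_{s\ge2}(1-2^{-s})\ge1/2$. Given (i), condition (ii) has probability $4^{-d}$, because $k_l\le T-2$. Given (iii), the set $\Sigma_k$ is uniformly distributed among the nonempty subsets of $I_k$, so (iv) has probability at least $2^{-d}$.

There are $\binom{T-2}{d-1}$ shapes. We may thus fix the forms so that the number $G$ of good shapes satisfies $G\approx T^{d-1}$. By (iv), distinct good shapes have distinct sets $\Sigma_k$.

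\medskip
\noindent\emph{Step 2: the measure.}
Let $\lambda=2^r$ satisfy $8^dG\le\lambda<2\cdot8^dG$. Put $A=\F_2^L$ and $B=\F_2^r$. A linear form over $\F_2$ acts in the obvious way on tuples with entries in any $\F_2$-vector space.

For $w\in(A^d)^T$ and $z\in B^{T-2}$, we define a point $y(w,z)\in[0,1)^d$ by its binary digits. Its $l$-th coordinate consists of $T$ blocks of length $dL+r$. The $j$-th block lists the $d$ components of $f_{l,j}(w)\in A^d$, \emph{starting with the $l$-th component}, and then lists $f'_{l,j}(z)\in B$. Let $\mu$ be the law of $y(w,z)$ for uniform $(w,z)$. It is supported on $\Gamma_N$, where
\[
N=2^{T(dL+r)}\le e^{CTL}.
\]
For an arbitrary $x\in[0,1)^d$, let $u_{l,j}(x)\in A$ be the first $L$ digits of the $j$-th block of $x_l$, and let $z_{l,j}(x)\in B$ be its last $r$ digits.

A \emph{box of shape $k$} is obtained by fixing the blocks indexed by $I_k$. Let $k$ be good. By (i) and (iii), the boxes of shape $k$ that carry mass all have the same mass, and their union is
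\[
O_k=\Big\{x:\sum_{(l,j)\in\Sigma_k}z_{l,j}(x)=0\Big\}.
\]
Since $|O_k|=1/\lambda$, each such box $R$ satisfies $\mu(R)=\lambda|R|$.

Let $V$ be the set from Lemma~\ref{binary}, and put
\[
E_k=\{x\in O_k:\ u_{l,k_l+1}(x)\in V\text{ for all }l\},\qquad E=\bigcup_{k\text{ good}}E_k.
\]
Then $|E_k|\ge8^{-d}/\lambda$. Distinct nonzero relations over $\F_2$ are linearly independent, so $|O_k\cap O_{k'}|=\lambda^{-2}$ for distinct good $k$ and $k'$. It follows that
\[
|E|\ge\frac{8^{-d}G}\lambda-\frac{G^2}{2\lambda^2}\ge\frac{8^{-d}G}{2\lambda}\gtrsim1.
\]

Now fix a box $R\subset O_k$ of good shape $k$. The condition $y(w,z)\in R$ determines $z$, and it restricts $w$ to a coset $\{w^0+a_k\otimes g:g\in A^d\}$. Along this coset, the word $u_{l,j}$ changes by $f_{l,j}(a_k)g_l$. By (ii), we may parametrize the coset by the words
\[
u^l=u_{l,k_l+1}(y),\qquad1\le l\le d.
\]
These words index the boxes $R_u$ of Proposition~\ref{realize}, with $K=L$. Hence hypothesis (a) of that proposition holds. Moreover, there are constants $\gamma_{l,j}\in A$, depending on $R$, such that on $R\cap\operatorname{supp}\mu$,
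\begin{equation}\label{words}
u_{l,j}(y)=\gamma_{l,j}+f_{l,j}(a_k)\,u^l.
\end{equation}

\medskip
\noindent\emph{Step 3: one perturbation for all shapes.}
For $h$ in the space $\mathcal G$ of Lemma~\ref{binary}, put
\[
\Phi_l(y;h)=\sum_{j=1}^Th(u_{l,j}(y))\in\F_2.
\]
Let $h$ run over a basis of $\mathcal G$, and let $l$ run over $1,\dots,d$. This gives $m\lesssim L^2$ bits $\phi_1(y),\dots,\phi_m(y)\in\{0,1\}$. With $s=\lceil4\log_2L\rceil$, define
\[
\beta(y)=\sum_{p=1}^m\phi_p(y)\,2^{-ps-1},\qquad\Xi=2^{(m+2)s}\le e^{CTL}.
\]
Let $P$ be the polynomial that Proposition~\ref{realize} associates with $\mu$, $\beta$ and $\Xi$.

For $\Pi\subset\{1,\dots,m\}$, the integer $\xi=2^{(m+1)s}+\sum_{p\in\Pi}2^{ps}$ satisfies
\[
\xi\beta(y)\equiv\frac12\sum_{p\in\Pi}\phi_p(y)+O(m2^{-s})\pmod1.
\]
Since $\Phi_l$ is linear in $h$, it follows that for any $h_1,\dots,h_d\in\mathcal G$ there is $1\le\xi\le\Xi$ with
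\begin{equation}\label{parity}
e(\xi\beta(y))=\prod_{l=1}^d(-1)^{\Phi_l(y;h_l)}+O(L^{-2})\qquad(y\in\Gamma_N).
\end{equation}

Let $x\in E_k$, and let $R$ be the box of shape $k$ that contains $x$. Put $v^l=u_{l,k_l+1}(x)\in V$. By \eqref{words}, on $R\cap\operatorname{supp}\mu$ we have
\[
\Phi_l(y;h)=\mathrm{const}+(\Theta_lh)(u^l),\qquad
(\Theta_lh)(u)=\sum_{j:\ f_{l,j}(a_k)=1}h(u+\gamma_{l,j}).
\]
The operator $\Theta_l$ preserves $\mathcal G$, and by (ii) it is a sum of an odd number of translations. These translations commute, and each of them squares to the identity. In characteristic two the cross terms of $\Theta_l^2$ cancel, so
\[
\Theta_l^2=\mathrm{Id}.
\]
Choose $h_l=\Theta_lg_{v^l}$. On $R\cap\operatorname{supp}\mu$, formula \eqref{parity} becomes
\[
e(\xi\beta(y))=\pm\prod_{l=1}^d(-1)^{g_{v^l}(u^l)}+O(L^{-2}),
\]
with a sign independent of $y$. This is hypothesis (b) of Proposition~\ref{realize}, and \eqref{goal} follows.

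\medskip
\noindent\emph{Step 4: the case $d=2$.}
Here the interference can be avoided, which saves the factor $s$ in $\log\Xi$. Keep the forms $f'_{l,j}$ random, but take
\[
f_{1,j}(w)=w_j,\qquad f_{2,j}(w)=w_{T+1-j}.
\]
Every shape satisfies (i) and (ii), with $a_k$ the $(k_1+1)$-th coordinate vector. In fact, $f_{l,j}(a_k)=1$ only for $j=k_l+1$.

Take $D,V,\alpha,\beta_0$ from Lemma~\ref{cyclic} with $K=L$, and carry out Step~2 with this set $V$. Put $\Xi=16^D\le e^{CL^2}$ and
\[
\beta(y)=\sum_{j=1}^T\beta_0(u_{1,j}(y))+4^{-D}\sum_{j=1}^T\beta_0(u_{2,j}(y)).
\]
For $x\in E_k$, let $R$ and $v^l$ be as in Step~3, and take $\xi=\alpha(v^1)+4^D\alpha(v^2)$. By \eqref{words}, only one term of each sum varies on $R\cap\operatorname{supp}\mu$. On that set, therefore,
\[
e(\xi\beta(y))=\omega\,e\big(\alpha(v^1)\beta_0(u^1)\big)\,e\big(\alpha(v^2)\beta_0(u^2)\big)+O(T2^{-D}),
\]
with a constant $\omega$ of modulus one. Proposition~\ref{realize} again gives \eqref{goal}.
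\end{proof}

\section{Conclusion}

We have established \eqref{G} and \eqref{O} in every dimension $d\ge1$, with $\Lambda=\Lambda_d$. It remains to assemble the polynomials into a single function. We use random translations, as in Stein's paper~\cite{stein61}.

\begin{proof}[Proof of Theorem~\ref{growth} and Theorem~\ref{high d}(a)]
We choose polynomials $P_k$, sets $E_k$ and integers $n_k$ recursively, starting with $n_0=1$. At stage $k\ge1$, put
\[
\varepsilon_k=2^{-k}(2n_{k-1}+1)^{-d},\qquad B_k=3+\sum_{l<k}\sup_n\|S_nP_l\|_\infty.
\]
Let $c$ be the constant in \eqref{G}. Since $\psi=o(\Lambda)$ and $\Lambda\to\infty$, there is $j_k>n_{k-1}$ such that
\[
c\,\varepsilon_k\Lambda(n)\ge B_k+k\psi(n)\qquad(n\ge j_k).
\]
Let $P_k$ and $E_k$ be the polynomial and the set given by \eqref{G} for $j=j_k$. The partial sums of $P_k$ are uniformly bounded. Hence the indices $n$ that witness \eqref{G} are all at most some $n_k\ge j_k$.

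By the Borel--Cantelli lemma for independent uniform translations, and by Fubini's theorem, there are $t_k\in\T^d$ such that almost every $x$ lies in infinitely many of the sets $E_k+t_k$. Set
\[
f=\sum_k\varepsilon_kP_k(\cdot-t_k)\in L^1(\T^d).
\]
If $x\in E_k+t_k$, then the $k$-th term has a partial sum of modulus at least $c\,\varepsilon_k\Lambda(n)$ at $x$, for some $j_k\le n\le n_k$. Since $\|S_nP_l\|_\infty\le3(2n+1)^d$, the later terms contribute at most $3$. The earlier terms contribute at most $B_k-3$. Thus $|S_nf(x)|\ge k\psi(n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{orlicz} and Theorem~\ref{high d}(b)]
Put
\[
\Phi(u)=u\Big(1+\sup_{1\le v\le\max(u,1)}\frac{\varphi(v)}v\Big).
\]
Then $\varphi\le\varphi(1)+\Phi$. The quotient $\Phi(u)/u\ge1$ is nondecreasing, and it is $o(\Lambda(u))$. For fixed $A,\varepsilon>0$ we therefore have
\[
\Phi(Au)\le\varepsilon u\Lambda(u)+C_{A,\varepsilon}u.
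\]
So the polynomials in \eqref{O} satisfy
\begin{equation}\label{cheap}
\int\Phi(A|P|)\to0\qquad\text{as }\delta\to0,\text{ for each fixed }A.
\end{equation}

We construct polynomials $g_1,g_2,\dots$ such that
\begin{equation}\label{sequence}
\int\Phi(2^k|g_k|)\le2^{-k}\ \text{ for all }k,\qquad\sup_kU^*g_k(x)=\infty\ \text{ for all }x.
\end{equation}
At stage $j$, let $k$ be the first unused index. Choose $\gamma>0$ so small that $\int\Phi(2^k|g|)\le2^{-k}$ whenever $|g|\le3j$ and $\|g\|_1\le5j\gamma$. Let $c<1$ be as in \eqref{O}, and choose $r$ with $(1-c)^r\le\gamma$.

Let $g_{k+1},\dots,g_{k+r}$ be translates of $(2j/c)P$, where $P$ satisfies \eqref{O}. By \eqref{cheap}, they obey the first condition in \eqref{sequence} if $\delta$ is small. By averaging over the translations, we can arrange that the compact set
\[
F=\Big\{x:\max_{1\le l\le r}U^*g_{k+l}(x)\le j\Big\}
\]
has measure at most $\gamma$. Uniform approximation of a continuous cutoff now gives a polynomial $g_k$ with $|g_k|\le3j$ and $\|g_k\|_1\le5j\gamma$, and with $|g_k|\ge j$ on $F$. Since $U^*g_k\ge|g_k|$, we have $\max_{0\le l\le r}U^*g_{k+l}\ge j$ everywhere. This proves \eqref{sequence}.

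Finally, let $m_k=\deg g_k$. Choose integers $a_k$ such that the intervals $[a_k-m_k-1,a_k+m_k]$ are positive, disjoint and increasing, and set
\[
f(x)=\sum_ke(a_k\sigma(x))\,g_k(x).
\]
The series converges absolutely in $L^1$. The sum $\sum_k|g_k|$ is a weighted average of the numbers $2^k|g_k|$. Hence $\Phi(|f|)\le\sum_k\Phi(2^k|g_k|)$ almost everywhere, and $f\in\varphi(L)$. For $|m|\le m_k$,
\[
S_{a_k+m}f-S_{a_k-m_k-1}f=e(a_k\sigma)\,U_mg_k.
\]
By \eqref{sequence}, the partial sums of $f$ are unbounded at every point.
\end{proof}

\end{document}
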